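\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}

\begin{document}

\title[Products of Neumann eigenvalues]{The ball maximizes the product of the first $m$ nonzero Neumann eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $m\geq2$, balls are the only maximizers of the product of the first $m$ nonzero Neumann eigenvalues among bounded Lipschitz domains of given volume in $\R^m$. This replaces the harmonic mean in the theorem of He, Li and Tang by the geometric mean. No larger power mean works in all dimensions. We also show that two equal balls maximize the shifted product $\mu_2\cdots\mu_{m+1}$.
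\end{abstract}

\maketitle

\section{Introduction}

Let $m\geq2$, and let $\Omega\subset\R^m$ be a nonempty bounded open set with Lipschitz boundary. We do not require $\Omega$ to be connected. Its Neumann eigenvalues, repeated according to multiplicity, are denoted by
\[
        0=\mu_0(\Omega)\leq\mu_1(\Omega)\leq\mu_2(\Omega)\leq\cdots .
\]
They are the min--max values of $\int_\Omega|\nabla u|^2\big/\int_\Omega u^2$ on $H^1(\Omega)$. The letter $B$ always stands for a ball with $|B|=|\Omega|$, and $B_R$ for the ball of radius $R$ about the origin.

Szeg\H{o} \cite{Sze54} and Weinberger \cite{Wei56} proved that $\mu_1(\Omega)\leq\mu_1(B)$. Because $\mu_1(B)=\cdots=\mu_m(B)$, one may try to replace $\mu_1(\Omega)$ here by a mean of $\mu_1(\Omega),\ldots,\mu_m(\Omega)$. For the harmonic mean, the resulting inequality is
\begin{equation}\label{eq:harmonic}
        \sum_{i=1}^m\frac1{\mu_i(\Omega)}\geq\frac m{\mu_1(B)} .
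\end{equation}
It was conjectured by Ashbaugh and Benguria \cite{AB93}. Xia and Wang \cite{XW23} obtained the version with $m-1$ terms, and He, Li and Tang \cite{HLT26} recently proved \eqref{eq:harmonic} in full. For the arithmetic mean the inequality is false, as a $2\times1$ rectangle shows \cite[p.~569]{AB93}. The geometric mean lies between the two.

\begin{question}\label{q:product}
Does the ball maximize $\mu_1\mu_2\cdots\mu_m$ at fixed volume?
\end{question}

In the plane this question is not new; we believe it is due to I.~Polterovich. Its analogue for triangles was posed by Laugesen and Siudeja \cite{LS09} and settled by Dai and Sun \cite{DS26}. Other product bounds appear in \cite{EP13}.

Inequality \eqref{eq:harmonic} has been carried over to space forms \cite{YZ26} and to Gauss space \cite{Chi26}. Two Euclidean results are closer to our subject. Li and Wang \cite{LW26} proved stability estimates for \eqref{eq:harmonic} and a sharper constraint on the pair $(\mu_1,\mu_2)$ in the plane. That constraint still allows $\mu_1\mu_2$ to exceed the value for the disk by about $21\%$. Chen and Yang \cite{CY26}, answering a question in \cite{BMN25}, proved the shifted inequality
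\begin{equation}\label{eq:shifted-harmonic}
        \sum_{i=2}^{m+1}\frac1{\mu_i(\Omega)}\geq\frac m{2^{2/m}\mu_1(B)},
\end{equation}
which contains the bound $\mu_2(\Omega)\leq2^{2/m}\mu_1(B)$ of Bucur and Henrot \cite{BH19}. As far as we know, Question~\ref{q:product} has remained open in every dimension.

We answer it affirmatively.

\begin{theorem}\label{thm:main}
Let $m\geq2$, and let $\Omega\subset\R^m$ be a bounded open set with Lipschitz boundary. Then
\[
        \prod_{i=1}^m\mu_i(\Omega)\leq\mu_1(B)^m ,
\]
with equality exactly when $\Omega$ is a ball.
\end{theorem}

By the arithmetic--geometric mean inequality, Theorem~\ref{thm:main} gives
\[
        \sum_{i=1}^m\mu_i(\Omega)^{-q}\geq m\,\mu_1(B)^{-q}
        \qquad\text{for every }q>0.
\]
The case $q=1$ is \eqref{eq:harmonic}. In the other direction, Proposition~\ref{prop:optimal} shows that for each power mean with positive exponent there are dimensions in which the ball is not a maximizer.

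Theorem~\ref{thm:main} is the case $k=0$ of the next result. Our proof treats all values of $k$ together.

\begin{theorem}\label{thm:shifted}
Under the same assumptions, for every integer $k\geq0$,
\[
        \prod_{i=1}^m\mu_{k+i}(\Omega)\leq4^k\mu_1(B)^m .
\]
Equality holds exactly when $k=0$ and $\Omega$ is a ball, or $k=1$ and $\Omega$ is the union of two disjoint balls of equal volume.
\end{theorem}

The case $k=1$ strengthens \eqref{eq:shifted-harmonic} in the same way that Theorem~\ref{thm:main} strengthens \eqref{eq:harmonic}.

\subsection{Proof strategy}
We keep Weinberger's idea of mass transplantation, but compare $\Omega$ with an ellipsoid $E$ determined by its spectrum. Put $\lambda=\mu_1(B_1)$. The semiaxes of $E$ are $(\lambda/\mu_{k+i}(\Omega))^{1/2}$ for $i=1,\ldots,m$. Under the pinching condition
\begin{equation}\label{eq:pinching}
        0<\mu_{k+m}(\Omega)\leq4\mu_{k+1}(\Omega),
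\end{equation}
we construct explicit functions $P_1,\ldots,P_m$ on $\R^m$ such that
\[
        \int_{\R^m}\Bigl(\tau+\sum_{i=1}^m
        \bigl(|\nabla P_i|^2-\mu_{k+i}(\Omega)P_i^2\bigr)\Bigr)_+dx
        \leq\tau|E|,
        \qquad \tau=\lambda+1-m.
\]
When $E$ is a ball, they agree on $E$ with its eigenfunctions. In general they are deformed by an antisymmetric matrix, chosen so that the main error terms cancel in the sum over $i$.

A parity argument then shows that $\Omega$ can be folded $k$ times and moved rigidly so that $P_i$ becomes a trial function for $\mu_{k+i}$. This yields $|\Omega|\leq2^k|E|$, which is the desired inequality under \eqref{eq:pinching}.

Finally, the factor $4$ in \eqref{eq:pinching} is exactly the cost of one more fold. A counterexample at level $k$ must violate \eqref{eq:pinching}, so it is also a counterexample at level $k+1$. Iterating would make the eigenvalues grow exponentially, which is impossible.

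\subsection{Organization of the paper}
Section~\ref{sec:topology} contains the folding argument. Section~\ref{sec:radial} collects estimates for the radial profile of the ball, and Section~\ref{sec:trial} constructs the trial functions. Both theorems are proved in Section~\ref{sec:proof}. Section~\ref{sec:future} concerns larger power means.

\section{Topological tools for the orthogonality conditions}\label{sec:topology}

The \emph{fold} onto a closed half-space is the map that fixes the half-space and reflects its complement into it. A \emph{$k$-folding} is a composition of isometries of $\R^m$ and at most $k$ folds. A $k$-folding is $1$-Lipschitz. Up to a null set, it divides $\R^m$ into at most $2^k$ disjoint open convex cells, on each of which it agrees with an isometry.

Let $\Gamma\subset O(m)$ be the group of diagonal matrices with entries $\pm1$. We consider bounded continuous maps $P=(P_1,\ldots,P_m):\R^m\to\R^m$ such that
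\begin{equation}\label{eq:admissible}
        P(\varepsilon x)=\varepsilon P(x)\quad(\varepsilon\in\Gamma),
        \qquad
        x\cdot P(x)\to+\infty\quad(|x|\to\infty).
\end{equation}

\begin{proposition}\label{prop:folding}
Let $P$ be such a map, let $k\geq0$, and let $u_0=1$ and $u_1,\ldots,u_{k+m-1}\in L^1(\Omega)$. There is a $k$-folding $\phi$ such that
\[
        \int_\Omega(P_i\circ\phi)\,u_j\,dx=0,
        \qquad 1\leq i\leq m,\quad 0\leq j\leq k+i-1.
\]
\end{proposition}

For radial $P$, the case $k=0$ is Weinberger's choice of center combined with a choice of axes as in \cite{AB93,XW23}. A single fold was used for Neumann eigenvalues in \cite{GNP09,BH19,FL22}. Our proof uses the standard parity method for Borsuk--Ulam theorems \cite{Mus12}, and is modeled on the theorem for Stiefel manifolds in \cite{CCFH20}. The additional ingredient is a closed manifold parametrizing repeated folds.

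\begin{proof}
\noindent\textbf{Step 1. One fold.}
Let $V$ be the manifold of $m\times(m+1)$ matrices with orthonormal rows. Given $U\in V$, choose a unit vector $\nu=(a,h)\in\R^m\times\R$ with $U\nu=0$ and $h\geq0$. Define
\[
        J_\nu x=\Bigl(x-\frac{a\cdot x}{1+h}\,a,\ -a\cdot x\Bigr),
        \qquad
        f_\nu(x)=x-2(a\cdot x-h)_+\frac a{|a|^2},
\]
where $f_\nu$ is the identity if $a=0$. The map $J_\nu$ is a linear isometry of $\R^m$ onto $\nu^\perp$, so $UJ_\nu\in O(m)$. Hence $\psi_U=UJ_\nu f_\nu$ is a $1$-folding that fixes the origin.

The vector $\nu$ is unique unless $h=0$. In that case
\[
        J_\nu f_\nu(x)=\bigl(x-(a\cdot x)a,\ |a\cdot x|\bigr),
\]
which does not depend on the sign of $\nu$. Moreover, on any bounded set $f_\nu$ is the identity once $|a|$ is small. Thus $\psi_U(x)$ is well defined and continuous in $(U,x)$. For $O\in O(m)$, the formulas give
\begin{equation}\label{eq:psi}
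        \psi_{OU}=O\circ\psi_U,
        \qquad
        \psi_{U(O\oplus1)}=\psi_U\circ O .
\end{equation}

\medskip
\noindent\textbf{Step 2. Repeated folds.}
We construct a closed manifold $\M_k$ with a left action of $O(m)$. To each $\zeta\in\M_k$ we attach a $k$-folding $\phi_\zeta$ fixing the origin and an $m\times(m+k)$ matrix $T(\zeta)$ with orthonormal rows, in such a way that
\[
        \phi_{O\zeta}=O\circ\phi_\zeta,\qquad T(O\zeta)=OT(\zeta).
\]
The second identity forces the action to be free.

Start with $\M_0=O(m)$ and $\phi_\zeta=T(\zeta)=\zeta$. For $k\geq1$, let $\M_k$ be the quotient of $V\times\M_{k-1}$ by the relation $(U(O\oplus1),\zeta)\sim(U,O\zeta)$, and set
\[
        O[U,\zeta]=[OU,\zeta],\qquad
        \phi_{[U,\zeta]}=\psi_U\circ\phi_\zeta,\qquad
        T([U,\zeta])=U\bigl(T(\zeta)\oplus1\bigr).
\]
These are well defined by \eqref{eq:psi}. The map $T$ is smooth, and $\phi_\zeta(x)$ is continuous in $(\zeta,x)$. Since we divide by a free action of the compact group $O(m)$, the space $\M_k$ is a closed manifold of dimension $\dim\M_{k-1}+m=\binom m2+km$.

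Consider the following $\dim\M_k$ equations:
\begin{equation}\label{eq:model}
        T_{ij}(\zeta)=0\qquad\text{whenever }j<i\text{ or }j>m .
\end{equation}
We claim that their solutions are nondegenerate and form one $\Gamma$-orbit. For $k=0$ this holds because a triangular orthogonal matrix is diagonal, and a skew-symmetric matrix is determined by its entries below the diagonal.

For $k\geq1$, the last column of $T([U,\zeta])$ is the last column of $U$. It vanishes exactly when $U=(O\,|\,0)$ with $O\in O(m)$. At such a point every matrix $(0\,|\,y)$ is tangent to $V$, so the last column is a submersion there. Its zero set in $\M_k$ is the equivariant copy $\{[(I\,|\,0),\zeta]\}$ of $\M_{k-1}$, on which $T=(T(\zeta)\,|\,0)$. The claim follows by induction.

\medskip
\noindent\textbf{Step 3. Counting zeros modulo two.}
Put $X=\M_k\times\overline{B_R}$ and $Y=\bigoplus_{i=1}^m\R^{k+i}$, so that $\dim X=\dim Y$. The group $\Gamma$ acts freely on $X$ by $\varepsilon(\zeta,y)=(\varepsilon\zeta,\varepsilon y)$, and it multiplies the $i$th summand of $Y$ by $\varepsilon_{ii}$. Define equivariant maps $H_0,H_1:X\to Y$ by
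\begin{align*}
        H_0(\zeta,y)_i&=\bigl(y_i;\ T_{i1},\ldots,T_{i,i-1};\
                         T_{i,m+1},\ldots,T_{i,m+k}\bigr),\\
        H_1(\zeta,y)_i&=\Bigl(\int_\Omega P_i(\phi_\zeta(x)+y)\,u_j(x)\,dx
                         \Bigr)_{j=0}^{k+i-1}.
\end{align*}
Since $|\phi_\zeta(x)|\leq|x|$ and $P$ is bounded, \eqref{eq:admissible} lets us fix $R$ so large that
\[
        y\cdot\int_\Omega P(\phi_\zeta(x)+y)\,dx>0
        \qquad(|y|=R,\ \zeta\in\M_k).
\]
Looking at the first entry of each summand, we see that $(1-t)H_0+tH_1$ has no zero on $\partial X$ for $0\leq t\leq1$.

Regard these maps as sections of the vector bundle $(X\times Y)/\Gamma$ over $X/\Gamma$. By Step~2, the section $H_0$ has exactly one zero, and that zero is nondegenerate. Suppose that $H_1$ had none. A small smooth perturbation of the homotopy, transverse to the zero section and equal to $H_0$ at $t=0$, would then vanish on a compact one-dimensional manifold with a single boundary point. This is impossible. Therefore $H_1(\zeta,y)=0$ for some $(\zeta,y)$, and we take $\phi=\phi_\zeta+y$.
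\end{proof}

\section{The radial profile of the ball}\label{sec:radial}

Let $\lambda=\mu_1(B_1)$. In polar coordinates, the corresponding eigenfunctions are $g(r)\theta_i$, where $g$ is a multiple of $r^{1-m/2}J_{m/2}(\sqrt\lambda\,r)$. We normalize $g(1)=1$. Then $g$ increases from $0$ to $1$ on $[0,1]$ and $g'(1)=0$; see \cite{Wei56}. Adding the energy identities of the $m$ eigenfunctions gives
\begin{equation}\label{eq:ball-energy}
        \int_0^1\Bigl(g'^2+(m-1)\frac{g^2}{r^2}-\lambda g^2\Bigr)r^{m-1}\,dr=0 .
\end{equation}
In particular,
\[
        \tau:=\lambda+1-m>0 .
\]
It is convenient to use the variable $s=r^2\in[0,1]$. Set
\begin{gather*}
        F(s)=\frac{g(\sqrt s)^2}{s},\qquad \ell=-\frac{F'}F,\\
        A=2-s,\qquad \Theta=\frac FA,\qquad
        L=-\frac{\Theta'}\Theta=\ell-\frac1A .
\end{gather*}
The function $F$ is smooth and positive near $[0,1]$. With $g$ and $g'$ evaluated at $\sqrt s$, we have
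\begin{equation}\label{eq:g-F}
        g^2=sF,\qquad g'^2=F(1-s\ell)^2 .
\end{equation}
Hence $\Theta(1)=1$ and $\ell(1)=1$.

\begin{lemma}\label{lem:profile}
We have $\lambda<m+2$ and, for $0\leq s\leq1$,
\begin{equation}\label{eq:L}
        0\leq L(s)\leq\frac{1-s}{A}\cdot\frac{m+3+s}{m+5} .
\end{equation}
Consequently $\Theta\geq1$, while $\Theta/A^2$ is increasing and at most $1$.
\end{lemma}

\begin{proof}
Let $j_1<j_2<\cdots$ be the positive zeros of $J_{m/2}$, and put $\alpha_n=\lambda/j_n^2$. Since $g>0$ on $(0,1]$, we have $\alpha_n<1$. The product formula for Bessel functions and Rayleigh's sums \cite[\S\S15.41, 15.51]{Wat44} read
\begin{gather}
        F(s)=F(0)\prod_n(1-\alpha_ns)^2,\notag\\
        \sum_nj_n^{-2}=\frac1{2(m+2)},\qquad
        \sum_nj_n^{-4}=\frac1{2(m+2)^2(m+4)} .\label{eq:Rayleigh}
\end{gather}
Thus $\ell(s)=\sum_n2\alpha_n/(1-\alpha_ns)$. From $\ell(1)=1$ we get $\alpha_n\leq1/3$, so
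\[
        (2-s)(1-\alpha_n)-(1-\alpha_ns)=(1-s)(1-2\alpha_n)\geq0 .
\]
Comparing the series term by term gives $A\ell(s)\geq\ell(1)=1$, that is, $L\geq0$.

By \eqref{eq:Rayleigh}, $\ell(0)=\lambda/(m+2)$ and $\sum_n2\alpha_n^2=\ell(0)^2/(m+4)$. The Cauchy--Schwarz inequality gives
\[
        \ell(0)^2\leq\ell(1)\sum_n2\alpha_n(1-\alpha_n)
        =\ell(0)-\frac{\ell(0)^2}{m+4}.
\]
Therefore $\ell(0)\leq(m+4)/(m+5)$, and in particular $\lambda<m+2$. As $\ell$ is convex, $\ell(s)\leq1-(1-s)/(m+5)$. Subtracting $1/A$ gives the upper bound in \eqref{eq:L}. The last assertions follow from $\Theta(1)=1$, $L\geq0$ and $(\log(\Theta/A^2))'=2/A-L>0$.
\end{proof}

The effect of deforming the ball into an ellipsoid will be measured by
\begin{equation}\label{eq:Q}
        Q(s)=\frac{1-s}{A^2}-\Bigl(s+\frac{25}8\Bigr)L(s)^2 .
\end{equation}

\begin{lemma}\label{lem:integral}
The number $\displaystyle\kappa=\int_0^1s^{m/2+1}\Theta(s)Q(s)\,ds$ is positive.
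\end{lemma}

\begin{proof}
Put
\[
        N(s)=\Bigl(\frac{m+3+s}{m+5}\Bigr)^2\Bigl(s+\frac{25}8\Bigr),
\]
and let $\beta$ be the probability measure on $[0,1]$ proportional to $s^{m/2+1}(1-s)\,ds$. By \eqref{eq:L}, $\kappa$ is at least a positive multiple of
\[
        \int\frac{\Theta}{A^2}\bigl(1-(1-s)N\bigr)\,d\beta .
\]
The logarithmic derivative of $(1-s)N$ is at most $-1+\frac25+\frac8{25}<0$. Hence both factors in the integrand are increasing. By Chebyshev's integral inequality, it suffices to show that $\int(1-s)N\,d\beta<1$.

The function $N$ is convex, so $N(s)\leq(1-s)N(0)+sN(1)$. Also,
\[
        \int(1-s)^2\,d\beta=\frac{24}{(m+8)(m+10)},\qquad
        \int s(1-s)\,d\beta=\frac{4(m+4)}{(m+8)(m+10)} .
\]
It follows that
\[
        \int(1-s)N\,d\beta\leq
        \frac{150(m+3)^2+33(m+4)^3}{2(m+5)^2(m+8)(m+10)} .
\]
The denominator exceeds the numerator by $2m^4+23m^3+24m^2+16m+538$.
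\end{proof}

\section{The ellipsoidal trial functions}\label{sec:trial}

The next proposition is the analytic core of the paper.

\begin{proposition}\label{prop:trial}
Let $0<b_1\leq\cdots\leq b_m\leq4b_1$ and $E=\{x:\sum_ib_ix_i^2<1\}$. There is a bounded Lipschitz map $P:\R^m\to\R^m$ satisfying \eqref{eq:admissible} such that
\[
        \Phi=\sum_{i=1}^m\bigl(|\nabla P_i|^2-\lambda b_iP_i^2\bigr)
\]
obeys
\begin{equation}\label{eq:trial-goal}
        \int_{\R^m}(\Phi+\tau)_+\,dx\leq\tau|E| .
\end{equation}
If $b_1<b_m$, the inequality is strict. If $b_1=b_m$, then $\Phi+\tau>0$ almost everywhere in $E$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1. The coefficients.}
Set
\[
        t_{ij}=\frac{b_j-b_i}{b_j+b_i}\in\Bigl[-\frac35,\frac35\Bigr],
        \qquad
        \rho_{ij}=\frac{b_j}{b_i}=\frac{1+t_{ij}}{1-t_{ij}},
\]
and define $w_1,\ldots,w_m$ recursively by
\begin{equation}\label{eq:w}
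        w_j=\frac{\lambda+1+\sum_{i<j}w_it_{ij}}{\lambda+1+\sum_{i>j}t_{ji}} .
\end{equation}
The numerator is positive and nondecreasing in $j$, and the denominator is positive and nonincreasing. Hence $0<w_1\leq\cdots\leq w_m$. Put
\[
        v_{ij}=\min(w_i,w_j),\qquad
        \xi_{ij}=\frac{v_{ij}t_{ij}}{w_i},\qquad
        c_{ij}=1-\xi_{ij}\in\Bigl[\frac25,\frac85\Bigr].
\]
The matrix $(w_i\xi_{ij})$ is antisymmetric, and \eqref{eq:w} says that
\begin{equation}\label{eq:balance}
        \sum_iw_i\xi_{ij}=(\lambda+1)(w_j-1).
\end{equation}
Summing over $j$ gives $\sum_jw_j=m$.

If $i\leq j$, then $\xi_{ij}=t_{ij}$. If $i>j$, then $t_{ij}\leq\xi_{ij}\leq0$. In both cases
\[
        \xi_{ij}\geq t_{ij},\qquad \xi_{ij}^2\leq\xi_{ij}t_{ij}\leq t_{ij}^2 .
\]
Since $0<c_{ij}\leq1-t_{ij}$, we obtain
\begin{equation}\label{eq:rho-c}
        \rho_{ij}c_{ij}^2\leq1-\xi_{ij}t_{ij},\qquad
        \rho_{ij}c_{ij}\leq1+\xi_{ij}.
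\end{equation}
Similarly,
\begin{equation}\label{eq:rho}
        \rho_{ij}\leq1+\frac{2\xi_{ij}}{1-t_{ij}}
        =1+2\xi_{ij}+\frac{2\xi_{ij}t_{ij}}{1-t_{ij}} .
\end{equation}

\medskip
\noindent\textbf{Step 2. Definition of $P$.}
For $x\in\overline E$, write $z_i=b_ix_i^2$ and $s=\sum_iz_i$. Define
\[
        D_i=2-\sum_jc_{ij}z_j\in\Bigl[\frac25,2\Bigr],
        \qquad
        P_i(x)=x_i\sqrt{w_i\,\Theta(s)\,D_i}.
\]
This formula is smooth near $\overline E$. Outside $\overline E$ we set $P(x)=P(\pi(x))$, where $\pi$ is the nearest-point projection onto $\overline E$. Then $P$ is bounded, Lipschitz and $\Gamma$-equivariant.

For $x\notin\overline E$ we have $x_i=(1+\sigma b_i)\pi_i(x)$ for some $\sigma>0$, and $\sigma\to\infty$ as $|x|\to\infty$. Since $\sum_ib_i\pi_i(x)^2=1$, it follows that $x\cdot P(x)\geq\sigma\sqrt{2w_1/5}$. Thus \eqref{eq:admissible} holds.

\medskip
\noindent\textbf{Step 3. A pointwise bound.}
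In this step, derivatives on $\partial E$ are taken from the inside. For $x\in\overline E\setminus\{0\}$, let $p_i=z_i/s$, so that $\sum_ip_i=1$. Put
\[
        W=\sum_iw_ip_i,\qquad
        \xi_i=\sum_jp_j\xi_{ij},\qquad
        \eta_i=\sum_jp_j\xi_{ij}t_{ij},
\]
and
\[
        S=\sum_iw_ip_i\eta_i=\sum_{i,j}v_{ij}t_{ij}^2\,p_ip_j .
\]
Then $D_i=A+s\xi_i$, and $\xi_i^2\leq\eta_i$ by Jensen's inequality. Antisymmetry gives the cancellation
\begin{equation}\label{eq:cancel}
        \sum_iw_ip_i\xi_i=0,
        \qquad\text{hence}\qquad
        \sum_iw_ip_iD_i=AW .
\end{equation}

Regard $G_i=w_i\Theta D_i$ as a function of $z$. Differentiating $P_i=x_i\sqrt{G_i}$, we find
\begin{gather*}
        |\nabla P_i|^2=G_i+2z_i\,\partial_{z_i}G_i
          +\sum_j\rho_{ij}z_iz_j\frac{(\partial_{z_j}G_i)^2}{G_i},\\
        \partial_{z_j}G_i=-w_i\Theta\,(c_{ij}+LD_i).
\end{gather*}
We also have $b_iP_i^2=z_iG_i$, $c_{ii}=1$ and $1+LA=A\ell$. Using \eqref{eq:cancel}, we arrive at
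\begin{equation}\label{eq:Phi}
        \frac\Phi\Theta=\sum_iw_iD_i-sAW(\lambda+2\ell)
        +s^2\sum_{i,j}w_ip_ip_j\,\rho_{ij}
          \Bigl(\frac{c_{ij}^2}{D_i}+2Lc_{ij}+L^2D_i\Bigr).
\end{equation}

We estimate the three parts of the last sum in turn. Since $\xi_i^2\leq\eta_i$, $A^2-s^2=4(1-s)$ and $D_i\leq2$,
\[
        \frac{1-\eta_i}{D_i}
        =\frac1A-\frac{s\xi_i}{A^2}+\frac{s^2\xi_i^2-A^2\eta_i}{A^2D_i}
        \leq\frac1A-\frac{s\xi_i}{A^2}-\frac{2(1-s)}{A^2}\,\eta_i .
\]
Therefore \eqref{eq:rho-c} and \eqref{eq:cancel} give
\begin{equation}\label{eq:first-two}
        \sum_{i,j}w_ip_ip_j\frac{\rho_{ij}c_{ij}^2}{D_i}
        \leq\frac WA-\frac{2(1-s)}{A^2}S,
        \qquad
        \sum_{i,j}w_ip_ip_j\,\rho_{ij}c_{ij}\leq W .
\end{equation}
For the third part we use \eqref{eq:rho}, whose last term is nonnegative, together with $D_i\leq2$:
\begin{equation}\label{eq:third}
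\begin{aligned}
        \sum_{i,j}w_ip_ip_j\,\rho_{ij}D_i
        &\leq\sum_iw_ip_i(A+s\xi_i)(1+2\xi_i)
           +4\sum_{i,j}\frac{v_{ij}t_{ij}^2\,p_ip_j}{1-t_{ij}}\\
        &\leq AW+\Bigl(2s+\frac{25}4\Bigr)S .
\end{aligned}
\end{equation}
In the last step we symmetrized in $i$ and $j$, which replaces $1/(1-t_{ij})$ by $1/(1-t_{ij}^2)\leq25/16$.

Insert \eqref{eq:first-two} and \eqref{eq:third} into \eqref{eq:Phi}, recalling that $L\geq0$. By \eqref{eq:g-F}, \eqref{eq:Q} and the identity $1/A+2L+AL^2=A\ell^2$, the result is
\begin{equation}\label{eq:majorant}
        \Phi+\tau\leq\Psi-2s^2\Theta QS,
\end{equation}
where
\[
        \Psi=\tau+\Theta\Bigl(\sum_iw_iD_i-AW\Bigr)+W\bigl(g'^2-\lambda g^2\bigr).
\]

\medskip
\noindent\textbf{Step 4. The sign of the majorant.}
The expression multiplying $\Theta$ can be written in two ways. From $D_i=\sum_jp_j(2-sc_{ij})$ and from \eqref{eq:balance},
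\begin{equation}\label{eq:two-forms}
\begin{aligned}
        \sum_iw_iD_i-AW&=\sum_{i\neq j}w_ip_j(2-sc_{ij})\\
        &=(m-W)A+s(\lambda+1)(W-1).
\end{aligned}
\end{equation}
At $s=1$ this equals $\lambda W-\tau$, so $\Psi=0$ on $\partial E$. Also $Q(1)=0$, and therefore $\Phi+\tau\leq0$ on $\partial E$. Since $\pi$ is $1$-Lipschitz, $|\nabla P_i(x)|\leq|\nabla P_i|(\pi(x))$ for almost every $x\notin E$. Hence
\begin{equation}\label{eq:outside}
        \Phi+\tau\leq0\qquad\text{almost everywhere outside }E .
\end{equation}

The first line of \eqref{eq:two-forms} is positive and equals
\[
        \lambda W-\tau+(1-s)\sum_{i\neq j}w_ic_{ij}p_j .
\]
Using $\Theta\geq1$ and $g'^2-\lambda g^2\geq-\lambda$, we deduce that
\begin{equation}\label{eq:Psi-positive}
        \Psi\geq(1-s)\sum_{i\neq j}w_ic_{ij}p_j>0\qquad(0<s<1).
\end{equation}
Furthermore, by antisymmetry and $t_{ij}^2\leq9/25$,
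\[
        \sum_{i\neq j}w_ic_{ij}p_j\geq\sum_{i\neq j}w_ic_{ij}p_ip_j
        =\sum_{i\neq j}w_ip_ip_j\geq\frac{25}9S .
\]
On the other hand, $\Theta\leq A^2$ gives $2s^2\Theta QS\leq2(1-s)S$. Thus the right-hand side of \eqref{eq:majorant} is nonnegative in $E$. Together with \eqref{eq:outside}, this shows that
\begin{equation}\label{eq:positive-part}
        \int_{\R^m}(\Phi+\tau)_+\,dx\leq\int_E\bigl(\Psi-2s^2\Theta QS\bigr)\,dx .
\end{equation}

\medskip
\noindent\textbf{Step 5. Integration.}
Use the coordinates $x_i=r\theta_i/\sqrt{b_i}$ with $\theta$ on the unit sphere, so that $s=r^2$ and $p_i=\theta_i^2$. The spherical mean of $W$ is $\frac1m\sum_iw_i=1$. By the second line of \eqref{eq:two-forms}, $\Psi$ is affine in $W$, and its spherical mean is
\[
        \tau+(m-1)F+g'^2-\lambda g^2 .
\]
Hence $\int_E\Psi\,dx=\tau|E|$ by \eqref{eq:ball-energy}. If $\overline S$ is the spherical mean of $S$, then \eqref{eq:positive-part} becomes
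\[
        \int_{\R^m}(\Phi+\tau)_+\,dx\leq\bigl(\tau-m\kappa\overline S\bigr)|E| .
\]
Lemma~\ref{lem:integral} now gives \eqref{eq:trial-goal}. If $b_1<b_m$, then $\overline S>0$ and the inequality is strict. If $b_1=b_m$, then $S=0$ and \eqref{eq:majorant} is an identity, so $\Phi+\tau>0$ in $E\setminus\{0\}$ by \eqref{eq:Psi-positive}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:shifted}]
Write $\mu_j=\mu_j(\Omega)$, and fix a corresponding orthogonal basis of eigenfunctions $u_0=1,u_1,u_2,\ldots$. Set
\[
        \Pi_k=\frac{\mu_{k+1}\cdots\mu_{k+m}}{4^k\mu_1(B)^m}.
\]
We must show that $\Pi_k\leq1$ and identify the cases of equality.

\medskip
\noindent\textbf{Step 1. The pinched case.}
Assume \eqref{eq:pinching}. Apply Proposition~\ref{prop:trial} with $b_i=\mu_{k+i}/\lambda$. Since $|E|=|B_1|\prod_ib_i^{-1/2}$ and $\mu_1(B)^m=\lambda^m(|B_1|/|\Omega|)^2$, we have
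\begin{equation}\label{eq:Pi-volume}
        \Pi_k=\Bigl(\frac{|\Omega|}{2^k|E|}\Bigr)^2 .
\end{equation}
Let $\phi$ be the $k$-folding given by Proposition~\ref{prop:folding}. The Lipschitz function $P_i\circ\phi$ is orthogonal to $u_0,\ldots,u_{k+i-1}$, so
\begin{equation}\label{eq:Rayleigh-trial}
        \int_\Omega|\nabla(P_i\circ\phi)|^2\,dx
        \geq\lambda b_i\int_\Omega(P_i\circ\phi)^2\,dx .
\end{equation}
Let $C_\alpha$ be the cells of $\phi$, and let $I_\alpha$ be the isometry that agrees with $\phi$ on $C_\alpha$. The multiplicity function $n=\sum_\alpha\mathbf 1_{I_\alpha(\Omega\cap C_\alpha)}$ satisfies $0\leq n\leq2^k$ and $\int n\,dx=|\Omega|$. Summing \eqref{eq:Rayleigh-trial} over $i$ and changing variables on each cell gives $\int\Phi\,n\,dx\geq0$. Consequently,
\begin{equation}\label{eq:chain}
        \tau|\Omega|\leq\int_{\R^m}(\Phi+\tau)\,n\,dx
        \leq2^k\int_{\R^m}(\Phi+\tau)_+\,dx
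        \leq2^k\tau|E| .
\end{equation}
By \eqref{eq:Pi-volume}, $\Pi_k\leq1$.

\medskip
\noindent\textbf{Step 2. Removing the pinching condition.}
Suppose that $\Pi_k\geq1$ and that \eqref{eq:pinching} fails. Then $\mu_{k+m+1}\geq\mu_{k+m}>4\mu_{k+1}>0$, and so
\begin{equation}\label{eq:shift}
        \Pi_{k+1}=\frac{\mu_{k+m+1}}{4\mu_{k+1}}\,\Pi_k>1 .
\end{equation}
If $\Pi_k>1$ for some $k$, then \eqref{eq:pinching} fails by Step~1, and therefore $\Pi_{k+1}>1$. By induction, $\Pi_l>1$ for all $l\geq k$.

However, $\mu_j$ is at most the $(j+1)$st Dirichlet eigenvalue of a cube contained in $\Omega$. Hence $\mu_j=O(j^{2/m})$ and $\Pi_l\to0$. This contradiction proves that $\Pi_k\leq1$ for every $k\geq0$.

\medskip
\noindent\textbf{Step 3. Equality.}
Suppose that $\Pi_k=1$. Since $\Pi_{k+1}\leq1$, \eqref{eq:shift} shows that \eqref{eq:pinching} holds. Step~1 therefore applies, with equality throughout \eqref{eq:chain}. By Proposition~\ref{prop:trial}, $E$ is a ball and $\Phi+\tau>0$ almost everywhere in $E$. It follows that $n=2^k$ almost everywhere in $E$. As $|\Omega|=2^k|E|$, we also have $n=0$ almost everywhere outside $E$.

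Thus there are exactly $2^k$ cells, and each $\Omega\cap C_\alpha$ agrees with the ball $I_\alpha^{-1}(E)$ up to a null set. These open balls are pairwise disjoint. Call their union $\Omega'$. Open sets that agree up to a null set have the same closure. Both $\Omega'$ and the Lipschitz set $\Omega$ equal the interior of their closure, so $\Omega=\Omega'$.

If $k\geq2$, then $\Omega$ has $2^k\geq k+2$ components, which gives $\mu_{k+1}=0$ and contradicts $\Pi_k=1$. Hence $k=0$ and $\Omega$ is a ball, or $k=1$ and $\Omega$ consists of two equal balls. Conversely, in these two cases $\mu_{k+1}=\cdots=\mu_{k+m}=2^{2k/m}\mu_1(B)$, so $\Pi_k=1$.
\end{proof}

\section{Larger means and open problems}\label{sec:future}

The geometric mean is the largest power mean for which the ball is optimal in every dimension.

\begin{proposition}\label{prop:optimal}
Let $q>0$. For every sufficiently large even $m$, there is a bounded convex domain $\Omega\subset\R^m$ such that
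\[
        \Bigl(\frac1m\sum_{i=1}^m\mu_i(\Omega)^q\Bigr)^{1/q}>\mu_1(B).
\]
\end{proposition}

\begin{proof}
Let $\lambda_d$ and $\omega_d$ be the first nonzero Neumann eigenvalue and the volume of the unit ball in $\R^d$. Section~\ref{sec:radial} shows that $d-1<\lambda_d<d+2$. Every other nonzero eigenvalue of this ball is at least $2d$. Indeed, modes of angular degree $l\geq2$ have eigenvalue at least $l(l+d-2)$. The remaining modes of degree $0$ or $1$ have eigenvalue at least $j_1^2$, where $j_1$ is the first positive zero of $J_{d/2}$, and $j_1^2>2(d+2)$ by \eqref{eq:Rayleigh}.

Take $m=2d$ with $d\geq6$. Let $\Omega$ be the product of two $d$-dimensional balls of radii $R$ and $1/R$, where $R^4=3/2$. Since $R^4\lambda_d<2d$, the first $m$ nonzero eigenvalues of $\Omega$ are $\lambda_dR^{-2}$ and $\lambda_dR^2$, each repeated $d$ times. By Stirling's formula,
\[
        \mu_1(B)=\lambda_{2d}\bigl(\omega_{2d}/\omega_d^2\bigr)^{1/d}\sim d
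        \qquad(d\to\infty).
\]
The ratio of the power mean to $\mu_1(B)$ therefore tends to
\[
        \Bigl(\frac{R^{2q}+R^{-2q}}2\Bigr)^{1/q}>1.\qedhere
\]
\end{proof}

Our results do not decide whether, in a fixed dimension, the ball maximizes the power mean for some small positive exponent. We also make no claim that the factor $4^k$ in Theorem~\ref{thm:shifted} is best possible when $k\geq2$; a union of $k+1$ equal balls gives only $(k+1)^2$. Finally, our construction relies on Euclidean ellipsoids, and it would be interesting to know whether the product inequality also holds in hyperbolic space.

\begin{thebibliography}{99}

\bibitem{AB93}
M.~S. Ashbaugh and R.~D. Benguria, \emph{Universal bounds for the low eigenvalues of Neumann Laplacians in $N$ dimensions}, SIAM J. Math. Anal. \textbf{24} (1993), 557--570.

\bibitem{BH19}
D.~Bucur and A.~Henrot, \emph{Maximization of the second non-trivial Neumann eigenvalue}, Acta Math. \textbf{222} (2019), 337--361.

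\bibitem{BMN25}
D.~Bucur, E.~Martinet and M.~Nahon, \emph{Sharp inequalities for Neumann eigenvalues on the sphere}, J. Differential Geom. (2025).

\bibitem{CCFH20}
Y.~H. Chan, S.~Chen, F.~Frick and J.~T. Hull, \emph{Borsuk--Ulam theorems for products of spheres and Stiefel manifolds revisited}, arXiv:1902.00935.

\bibitem{CY26}
D.~Chen and C.~Yang, \emph{Sharp shifted reciprocal sums of Neumann eigenvalues on space forms}, arXiv:2607.25927.

\bibitem{Chi26}
F.~Chiacchio, \emph{A sharp Gaussian harmonic-mean inequality for Neumann eigenvalues of the Ornstein--Uhlenbeck operator}, arXiv:2607.28328.

\bibitem{DS26}
G.~Dai and Y.~Sun, \emph{Sharp Neumann eigenvalue means on triangles}, arXiv:2609.38953.

\bibitem{EP13}
C.~Enache and G.~A. Philippin, \emph{Some inequalities involving eigenvalues of the Neumann Laplacian}, Math. Methods Appl. Sci. \textbf{36} (2013), 2145--2153.

\bibitem{FL22}
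P.~Freitas and R.~S. Laugesen, \emph{Two balls maximize the third Neumann eigenvalue in hyperbolic space}, arXiv:2009.09980.

\bibitem{GNP09}
A.~Girouard, N.~Nadirashvili and I.~Polterovich, \emph{Maximization of the second positive Neumann eigenvalue for planar domains}, J. Differential Geom. \textbf{83} (2009), 637--661.

\bibitem{HLT26}
Y.~He, Y.~Li and Q.~Tang, \emph{A proof of the Ashbaugh--Benguria conjecture for reciprocal sums of Neumann eigenvalues}, arXiv:2606.08271.

\bibitem{LS09}
R.~S. Laugesen and B.~A. Siudeja, \emph{Maximizing Neumann fundamental tones of triangles}, J. Math. Phys. \textbf{50} (2009), 112903.

\bibitem{LW26}
Y.~Li and Z.~Wang, \emph{Spectral and geometric stability for the reciprocal sum of Neumann eigenvalues}, arXiv:2607.19008.

\bibitem{Mus12}
O.~R. Musin, \emph{Borsuk--Ulam type theorems for manifolds}, Proc. Amer. Math. Soc. \textbf{140} (2012), 2551--2560.

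\bibitem{Sze54}
G.~Szeg\H{o}, \emph{Inequalities for certain eigenvalues of a membrane of given area}, J. Rational Mech. Anal. \textbf{3} (1954), 343--356.

\bibitem{Wat44}
G.~N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Wei56}
H.~F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. \textbf{5} (1956), 633--636.

\bibitem{XW23}
C.~Xia and Q.~Wang, \emph{On a conjecture of Ashbaugh and Benguria about lower eigenvalues of the Neumann Laplacian}, Math. Ann. \textbf{385} (2023), 863--879.

\bibitem{YZ26}
J.~You and H.~Zhang, \emph{Reciprocal sums of Neumann eigenvalues in non-Euclidean space forms}, arXiv:2606.27848.

\end{thebibliography}

\end{document}
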